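# The Dashen–Hasslacher–Neveu formula for the mass of the $\phi^4$ kink, uniformly in the volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $\phi^4$ quantum field theory in $1+1$ dimensions with a double-well potential. The mass of its kink is defined as the difference of the ground state energies for antiperiodic and periodic boundary conditions. We prove that at weak coupling it equals the classical kink energy plus the one-loop correction predicted by Dashen, Hasslacher and Neveu in 1974, up to an error that vanishes like a power of the coupling constant. There is no ultraviolet cutoff, and the estimate is uniform in the volume. The upper bound uses a Gaussian measure analogous to a trial state from the theory of the strongly coupled polaron. The lower bound uses reflection positivity and a Peierls argument whose weights are exact to one-loop order.

## 1 Introduction

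### 1.1 The Model

The $\phi^4$ kink is the standard example of a soliton in a relativistic quantum field theory. The formal Hamiltonian is
$$\int\Big(\tfrac12\pi^2+\tfrac12(\partial_x\phi)^2+\tfrac\lambda4\big(\phi^2-\tfrac{m^2}{2\lambda}\big)^2\Big)dx,$$
where $m$ is the mass of small oscillations in either well. We choose units with $m=2$ and set $\alpha^2=2/\lambda$, so that weak coupling means $\alpha\to\infty$. Let
$$U(s)=\frac{(s^2-\alpha^2)^2}{2\alpha^2},\qquad P(s)=U(s)-2s^2,\qquad \omega(p)=\sqrt{p^2+4}.$$

On a circle of length $L$, let $\phi$ be the free field of mass $2$ with $\phi(x+L)=\pm\phi(x)$. On the corresponding Fock space we define
$$H^\pm_L=d\Gamma(\omega)+c^\pm(L)+\int_0^L{:}P(\phi(x)){:}\,dx,\qquad c^\pm(L)=\int_{\mathbb R}\log\big(1\mp e^{-L\omega(p)}\big)\frac{dp}{2\pi}.\tag{1.1}$$
Throughout, Wick ordering refers to the free field of mass $2$ in infinite volume. This is the usual renormalization condition for the kink [6]. The Casimir energies $c^\pm(L)$ are exponentially small in $L$, and are included to make space and Euclidean time exactly interchangeable.

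The operators $H_L^\pm$ are self-adjoint and bounded below, and their semigroups are trace class [14, 16, 20]. An antiperiodic field has to pass from one well to the other, and the kink mass is
$$M(\alpha,L)=\inf\sigma(H_L^-)-\inf\sigma(H_L^+).\tag{1.2}$$

### 1.2 The classical kink

The classical kink $\alpha\tanh x$ has energy $M_{\rm cl}=\frac43\alpha^2$. The Hessian of the energy at the kink is
$$h_0=-\partial_x^2+4+v_0,\qquad v_0(x)=-6\,\mathrm{sech}^2x .$$
For $\nu\in\mathbb R$ let $\kappa=\sqrt{\nu^2+4}$ and $G_\nu=(-\partial_x^2+\kappa^2)^{-1}$. We write $\det_2(1+A)=\det\big((1+A)e^{-A}\big)$.

**Lemma 1.1.** *The following statements hold.*

(i) *The kernel of $h_0$ is spanned by $e_0=\frac{\sqrt3}2\mathrm{sech}^2x$, and $h_0\ge3$ on its orthogonal complement.*

(ii) *For $\nu\ne0$,*
$$f(\nu):=\log{\det}_2(1+v_0G_\nu)=\log\frac{(\kappa-1)(\kappa-2)}{(\kappa+1)(\kappa+2)}+\frac6\kappa .$$
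*This function is negative and increasing in $|\nu|$. It is $O(|\nu|^{-3})$ at infinity and has a logarithmic singularity at zero.*

(iii) $\displaystyle M_1:=\frac1{4\pi}\int_{\mathbb R}f(\nu)\,d\nu=\frac1{2\sqrt3}-\frac3\pi .$

The proof is given in Section 4. The zero mode $e_0$ comes from translation invariance.

### 1.3 Motivation and goal of this work

Dashen, Hasslacher and Neveu [8] computed the first quantum correction to the kink mass by summing the zero-point energies of the modes of $h_0$. Their prediction can be stated as follows.

**Conjecture.** *As $\alpha\to\infty$, the kink mass in infinite volume is $M_{\rm cl}+M_1+o(1)$. In the original units,*
$$M=\frac{m^3}{3\lambda}+m\Big(\frac1{4\sqrt3}-\frac3{2\pi}\Big)+o(1)\qquad(\lambda\to0).$$

The formula is the starting point of the quantum theory of solitons; see [6, 13] and the recent survey [9]. Its formal derivations subtract two divergent sums, and the outcome depends on how they are regularized [19].

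On the rigorous side, Glimm, Jaffe and Spencer [15] proved that the model has two phases at weak coupling, and Fröhlich [11] constructed soliton sectors. Bellissard, Fröhlich and Gidas [3] bounded the soliton mass from below by a surface tension of order $1/\lambda$. Stuart [21] obtained the shift $M_1$ from the limiting quadratic Hamiltonian of the theory with a spatial cutoff on the interaction. Aida [1] studied the semiclassical ground state energy of $P(\phi)_2$ Hamiltonians in a fixed volume with nondegenerate minima. To our knowledge the conjecture has remained open in infinite volume.

The difficulty is the order of limits. Both energies in (1.2) contain corrections proportional to $L$, so expanding them separately says nothing once $L\to\infty$ at fixed coupling. Moreover, in a large volume the vacuum itself contains many virtual kink–antikink pairs.

Our upper bound is related to the work of Mitrouskas, Myśliwy and Seiringer [18] on the Fröhlich polaron, where a classical minimizer also breaks translation invariance. They dress the classical state with the Bogoliubov vacuum of the nonzero modes of the Hessian and superpose its translates. The superposition removes the spurious zero-point energy of the zero modes, which yields the correct constant in the upper bound. (The matching lower bound for the polaron is due to Brooks and Seiringer [5].) For the kink we use a Gaussian trial measure, which likewise treats the zero mode separately, and insert it into the exact vacuum.

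## 2 Main Result

**Theorem 2.1.** *For every sufficiently small $\varepsilon>0$ there are constants $C,\alpha_0$ such that*
$$\Big|M(\alpha,L)-\frac43\alpha^2-\frac1{2\sqrt3}+\frac3\pi\Big|\le C\alpha^{-\varepsilon}\log\alpha$$
*for all $\alpha\ge\alpha_0$ and all $L\ge\alpha^{4\varepsilon}$.*

Since $L$ is not restricted from above, the estimate holds for both $\limsup_{L\to\infty}M(\alpha,L)$ and $\liminf_{L\to\infty}M(\alpha,L)$. This proves the conjecture for the kink mass (1.2).

*Remark 2.1.* We do not prove that $M(\alpha,L)$ converges as $L\to\infty$, and we do not study its relation to the representations constructed in [11]. The exponent $\varepsilon$ is not optimized; the true error is expected to be of order $\alpha^{-2}$.

From now on $\varepsilon$ is fixed and small, $\alpha$ is large, and
$$\ell=\alpha^\varepsilon,\qquad\delta=\ell^{-1},\qquad\theta=\alpha^{-1/20},\qquad M=M_{\rm cl}+M_1 .$$
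We choose $w\in[\ell^3,2\ell^3]$ such that $L/w$ is an integer. Constants $C,c>0$ do not depend on $\alpha$, $L$ or the time extent $T$. In expressions like $\alpha^{C\varepsilon}$ they are also independent of $\varepsilon$. We write $O(\alpha^{-\infty})$ for quantities that decay faster than every power of $\alpha$.

### 2.1 Bogoliubov Hamiltonian

We first describe the trial state informally. The fluctuations around the kink are governed by $\mathbb H=d\Gamma(\omega)+\frac12\int v_0{:}\phi^2{:}$, whose lowest energy is $M_1$. In the coordinate $q=\phi(e_0)$ this operator describes a free particle.

Let $\Upsilon$ be the Bogoliubov vacuum on the modes orthogonal to $e_0$, multiplied by $e^{-q^2}$. Its energy is $M_1+\frac12$, which is too large. The Weyl operators $e^{-iy\pi(e_0)}$ translate the kink to first order. In analogy with [18], we therefore pass to
$$\int_{\mathbb R}dy\;e^{-\delta y^2/(2-\delta)}\,e^{-iy\pi(e_0)}\Upsilon .\tag{2.1}$$
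This is the ground state of $\mathbb H+\frac12\delta^2q^2$, and its $\mathbb H$-energy is $M_1+\delta/4$. The Gaussian weight does not appear in [18]. We need it to keep the kink inside a finite window.

### 2.2 Trial state and variational estimate

We use (2.1) through its Euclidean path measure. Let $k$ be a smooth odd function with $k=\tanh$ on $[0,\ell]$, with $k=1$ on $[\ell+1,\infty)$, and with $\tanh\le k\le1$ on $[0,\infty)$. We choose it so that the first three derivatives of $k-\tanh$ are $O(e^{-2\ell})$. Set
$$v=-6(1-k^2)\ge v_0,\qquad e=k'/\|k'\|_2 .$$
On the slab $\Sigma=[0,2w]\times\mathbb R/T\mathbb Z$ we center $k,v,e$ at $x=w$. The trial measure is the centered Gaussian measure with covariance
$$\big(-\partial_t^2+h+\delta^2|e\rangle\langle e|\big)^{-1},\qquad h=-\partial_x^2+4+v,\tag{2.2}$$
with Dirichlet conditions at $x=0$ and $x=2w$. The projection acts on the variable $x$. Outside $\Sigma$ we keep the interacting field, with its sign reversed on one side.

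Let $Z^\pm_{L,T}=\operatorname{Tr}e^{-TH_L^\pm}$. The trial measure gives the upper bound in the following statement.

**Proposition 2.2.** *For $L\ge\alpha^{4\varepsilon}$, $T\in2\ell\mathbb N$ and $\alpha$ large,*
$$M-C\frac{\log\alpha}{\ell}-\frac{\log L}T\le-\frac1T\log\frac{Z^-_{L,T}}{Z^+_{L,T}}\le M+C\frac{\log\alpha}\ell .$$

Theorem 2.1 follows by letting $T\to\infty$. The proposition also gives the same asymptotics for the surface tension, where $L,T\to\infty$ with $\log L=o(T)$.

## 3 Proof of Proposition 2.2

### 3.1 The partition functions

Let $D=-\Delta+4$ on the $L\times T$ torus, periodic in $t$ and periodic or antiperiodic in $x$. Let $\mu^\pm$ be the Gaussian measure with covariance $D^{-1}$. For an event $\mathcal E$ we set
$$Z^\pm_{L,T}[\mathcal E]=\mathsf n^\pm_{L,T}\int_{\mathcal E}e^{-\int{:}P(\phi){:}}d\mu^\pm,\qquad\mathsf n^\pm_{L,T}=\operatorname{Tr}e^{-T(d\Gamma(\omega)+c^\pm(L))}.$$

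We use the following standard facts [14, 16, 20]. By Nelson's estimate the exponential lies in every $L^p$ with $p<\infty$. The Feynman–Kac formula, applied in either direction, gives
$$Z^+_{L,T}=\operatorname{Tr}e^{-TH_L^+}=\operatorname{Tr}e^{-LH_T^+},\qquad Z^-_{L,T}=\operatorname{Tr}e^{-TH_L^-}=\operatorname{Tr}\big(\mathsf s\,e^{-LH_T^+}\big),\tag{3.1}$$
where $\mathsf s$ implements $\phi\mapsto-\phi$. The normalizations in the two directions agree because, by Poisson summation,
$$\log\mathsf n^\pm_{L,T}=\frac{LT}{8\pi}\sum_{(i,j)\ne0}(\pm1)^i\int_0^\infty e^{-4s-(i^2L^2+j^2T^2)/4s}\,\frac{ds}{s^2}.$$
By the Markov property, an event depending on a closed horizontal or vertical strip replaces the corresponding semigroup factor in (3.1) by an operator with a smaller nonnegative kernel. This operator is self-adjoint if the event is invariant under reflection of the strip.

A *box event* is an event $\mathcal E$ that depends only on the field in $[0,2w]\times[0,\ell]$ and is invariant under both reflections of this box. Let $\mathbb T$ be the periodic $4w\times2\ell$ torus, which consists of four boxes. Write $Z_{\mathbb T}=Z^+_{4w,2\ell}$, and let $\mu$ be the Gaussian measure on $\mathbb T$. Its normalization is $\mathsf n^+_{4w,2\ell}=1+O(\alpha^{-\infty})$. Let $\widehat{\mathcal E}$ be the event that $\mathcal E$ occurs in all four boxes, and put
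$$z(\mathcal E)=Z_{\mathbb T}[\widehat{\mathcal E}]^{1/4}.$$
On the large torus, let $n=T/\ell$, and let $\mathcal E(x)$ be the event that $\mathcal E$ occurs in all $n$ boxes $[x,x+2w]\times[j\ell,(j+1)\ell]$.

**Lemma 3.1.** *Let $\mathcal E$ be a box event.*

(i) *We have $Z^+_{L,T}[\mathcal E]/Z^+_{L,T}\le\big(Z^+_{L,T}[\mathcal E(0)]/Z^+_{L,T}\big)^{1/n}$.*

(ii) *If $\mathcal E$ is invariant under $\phi\mapsto-\phi$ and the intervals $(x_i,x_i+2w)$, $1\le i\le r$, are disjoint on the circle, then*
$$Z^\pm_{L,T}\big[\mathcal E(x_1)\cap\dots\cap\mathcal E(x_r)\big]\le z(\mathcal E)^{rn}\,Z^+_{L,T}.$$

This is a form of the chessboard estimate [12]. It is proved in Section 4.

### 3.2 A short guide to the proof

**Heuristic picture.** In the antiperiodic theory a kink line runs through the whole time interval and costs $e^{-M\ell}$ in each time step of length $\ell$. We can afford to lose a power of $\alpha$ per step, because this changes the mass only by $O(\ell^{-1}\log\alpha)$. On the other hand, $\mathbb T$ is so small compared with $\alpha$ that Laplace's method applies on it. Lemma 3.1 transfers the resulting estimates to arbitrary volumes, and the extensive vacuum energy cancels exactly.

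**Outline.** Sections 3.3 and 3.4 develop Laplace's method on $\mathbb T$. In Section 3.5 we apply it to two box events, one that detects a kink and one that detects a departure from both vacua. The first gives the lower bound in Section 3.6. The second allows us to insert the trial measure in Section 3.7.

### 3.3 Further preliminaries

For a smooth background $\Phi$, let $S(\Phi)=\int\big(\frac12|\nabla\Phi|^2+U(\Phi)\big)$. Substituting $\phi=\Phi+\eta$ on $\mathbb T$, the Cameron–Martin formula turns $e^{-\int:P(\phi):}d\mu(\phi)$ into
$$e^{-S(\Phi)-Q_\Phi(\eta)-R_\Phi(\eta)}\,d\mu(\eta),\tag{3.2}$$
where
$$Q_\Phi=\frac12\int(U''(\Phi)-4){:}\eta^2{:},\qquad R_\Phi=\int\Big((U'(\Phi)-\Delta\Phi)\eta+\frac{2\Phi}{\alpha^2}{:}\eta^3{:}+\frac{{:}\eta^4{:}}{2\alpha^2}\Big).$$

Besides the vacua $\Phi=\pm\alpha$, we need the kink–antikink pairs
$$\Phi_y(x,t)=\begin{cases}\alpha k(x-y_1),&0\le x\le2w,\\-\alpha k(x-y_2),&2w\le x\le4w.\end{cases}$$
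Let $\mathcal Y=[\frac w4,\frac{7w}4]\times[\frac{9w}4,\frac{15w}4]$ and $\mathcal K=\{\pm\Phi_y:y\in\mathcal Y\}$. Let $\mathcal Y'$ be the rectangle obtained by enlarging $\mathcal Y$ by $1$ on each side. For $y\in\mathcal Y'$ we have $S(\Phi_y)=4\ell M_{\rm cl}+O(\alpha^{-\infty})$, and $U'(\Phi_y)-\Delta\Phi_y=O(\alpha^{-\infty})$ in $C^1$.

We write $s(\psi)=\alpha^{-2}S(\alpha\psi)=\frac12\int_{\mathbb T}\big(|\nabla\psi|^2+(1-\psi^2)^2\big)$, and
$$m_i(\psi,t)=\frac1w\int_{iw}^{(i+1)w}\psi(x,t)\,dx .$$

**Lemma 3.2.** *Let $\psi\in H^1(\mathbb T)$ be real.*

(i) *We have $s(\psi)\ge cw^{-2}\min_\pm\|\psi\mp1\|_2^2$.*

(ii) *Suppose that, for $i=0$ and for $i=2$, the four numbers $m_j(\psi,t)$ with $j\in\{i,i+1\}$, $t\in\{0,\ell\}$ are neither all larger than $\frac14$ nor all smaller than $-\frac14$. Then*
$$s(\psi)\ge\tfrac{16}3\ell-2\ell e^{-\ell}+cw^{-2}\operatorname{dist}_{L^2}(\psi,\alpha^{-1}\mathcal K)^2 .$$

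The next lemma compares finite-volume determinants with $f$. It covers two geometries:

- the interval $[0,2w]$ with Dirichlet conditions and $V=v(\cdot-w)$, where we set $N=1$;
- the circle of length $4w$ with $V=v(\cdot-y_1)+v(\cdot-y_2)$ and $y\in\mathcal Y'$, where we set $N=2$.

In both cases $\widetilde G_\nu$ denotes the inverse of $-\partial_x^2+\kappa^2$.

**Lemma 3.3.** *For $1\le\gamma\le1+2\theta$ and $|\nu|\ge\delta$, the operator $-\partial_x^2+\kappa^2+\gamma V$ is strictly positive and*
$$\big|\log{\det}_2(1+\gamma V\widetilde G_\nu)-Nf(\nu)\big|\le C\theta\ell^2\kappa^{-3}.$$
*On the circle, $-\partial_x^2+4+\gamma V+\sum_{i=1}^2|e(\cdot-y_i)\rangle\langle e(\cdot-y_i)|\ge\frac34$.*

Both lemmas are proved in Section 4.

Finally we need two tools from Gaussian analysis on $\mathbb T$. For a distribution $F$ let $\|F\|_-=\sup_{0<s\le1}s^{1/4}\|e^{s\Delta}F\|_\infty$. Writing $u=e^\Delta u-\int_0^1\Delta e^{s\Delta}u\,ds$ gives
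$$|\langle F,u\rangle|\le C\|F\|_-\big(\|u\|_1+\|u\|_1^{1/2}\|\nabla u\|_1^{1/2}\big).\tag{3.3}$$
If $W$ has law $\mu$, then $\mathcal W=1+\sum_{j=1}^4\|{:}W^j{:}\|_-$ satisfies $\mathbb E\mathcal W^8\le\alpha^{C\varepsilon}$. This is the usual regularity estimate for Wick powers [7]. It follows by Sobolev embedding from the hypercontractive bound $\|e^{s\Delta}{:}W^j{:}(x)\|_{L^p(\mu)}\le C_p(1+|\log s|)^{j/2}$.

The second tool is Talagrand's transport inequality [22], in the infinite-dimensional form of [10]. If $\tilde\mu$ has finite relative entropy $H(\tilde\mu|\mu)$, there are random fields $W$ and $X\in H^1$ such that $W$ has law $\mu$, $W+X$ has law $\tilde\mu$, and $\frac12\mathbb E\langle X,DX\rangle\le H(\tilde\mu|\mu)$. We apply it to $\tilde\mu\propto1_{\mathcal E}e^{-F}\mu$, where $F$ is a Wick polynomial of degree four with positive leading coefficient. This gives
$$-\log\int_{\mathcal E}e^{-F}d\mu\ge\mathbb E\big[F(W+X)+\tfrac12\langle X,DX\rangle\big],\qquad W+X\in\mathcal E\ \text{ a.s.}\tag{3.4}$$
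The Wick powers of $W+X$ are given by the binomial formula. This way of estimating Euclidean field theories follows Barashkov and Gubinelli [2].

### 3.4 The Laplace estimates

Let $\Pi$ be the projection in $L^2(\mathbb T)$ onto momenta $|p|\le\alpha^{1/10}$. We say that $\phi$ is *near* $\Phi$ if $\|\Pi(\phi-\Phi)\|_2\le\alpha^{3/5}$. Let $\mathcal V$ be the event that $\phi$ is near $\alpha$ or $-\alpha$. Let $\mathcal N$ be the event that $\phi$ is near some element of $\mathcal K$.

The box event that detects a kink is
$$\mathcal M=\{m_0(\phi,0),\ m_1(\phi,0),\ m_0(\phi,\ell),\ m_1(\phi,\ell)\text{ do not all have the same sign}\}.$$

**Lemma 3.4.** *We have $Z_{\mathbb T}[\mathcal V^c]\le e^{-\alpha}$ and $Z_{\mathbb T}[\widehat{\mathcal M}\setminus\mathcal N]\le e^{-4\ell M_{\rm cl}-\alpha}$.*

*Proof.* Apply (3.4) with $F=\int{:}P{:}$, and write $X=\alpha\psi$. The quantity under the expectation equals
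$$\alpha^2s(\psi)+\alpha\langle2\psi^3-6\psi,W\rangle+3\langle\psi^2-1,{:}W^2{:}\rangle+\frac2\alpha\langle\psi,{:}W^3{:}\rangle+\frac1{2\alpha^2}\langle1,{:}W^4{:}\rangle .$$
With $Y=s(\psi)+|\mathbb T|$ we have $\|\psi\|_4^4+\|\nabla\psi\|_2^2\le CY$. Each polynomial $p$ appearing above has degree at most three, so
$$\|p(\psi)\|_1\le\alpha^{C\varepsilon}Y^{3/4},\qquad\|\nabla p(\psi)\|_1\le CY .$$
By (3.3) and Young's inequality, the terms containing $W$ are bounded in absolute value by $\alpha^{1+C\varepsilon}\mathcal WY^{7/8}\le\alpha Y+\alpha^{1+C\varepsilon}\mathcal W^8$. Hence
$$-\log Z_{\mathbb T}[\mathcal E]\ge(\alpha^2-\alpha)\,\mathbb E\,s(\psi)-\alpha^{1+C\varepsilon}.\tag{3.5}$$

Outside an event of probability $O(\alpha^{-\infty})$ we have $\|\Pi W\|_2\le\alpha^{1/2}$, and $|m_i(W,t)|<\alpha/4$ for all $i$ and $t\in\{0,\ell\}$. On the exceptional event we use $s\ge0$.

If $\mathcal E=\mathcal V^c$, then outside the exceptional event $\|\psi\mp1\|_2\ge\frac12\alpha^{-2/5}$ for both signs. If $\mathcal E=\widehat{\mathcal M}\setminus\mathcal N$, then $\psi$ satisfies the hypothesis of Lemma 3.2(ii) there, and has distance at least $\frac12\alpha^{-2/5}$ from $\alpha^{-1}\mathcal K$. By Lemma 3.2, the right side of (3.5) exceeds $0$, respectively $4\ell M_{\rm cl}$, by at least $\alpha^{6/5-C\varepsilon}-\alpha^{1+C\varepsilon}\ge\alpha$. ∎

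**Lemma 3.5.** *Let $\Phi=\pm\alpha$, or $\Phi=\pm\Phi_y$ with $y\in\mathcal Y'$. Then*
$$\int_{\|\Pi\eta\|_2\le2\alpha^{3/5}}e^{-R_\Phi(\eta)/\theta}\,d\mu(\eta)\le C .$$

*Proof.* We apply (3.4) with $F=R_\Phi/\theta$, and set $Y=1+\|X\|_{H^1}^2+\alpha^{-2}\|X\|_4^4$.

First consider the cubic term in $X$ alone. If $\|\Pi W\|_2\le\alpha^{1/2}$, then $\|\Pi X\|_2\le3\alpha^{3/5}$ and so $\|\Pi X\|_\infty\le C\alpha^{7/10}$. At points where $|X|\le2\|\Pi X\|_\infty$ we have $|X|^3/\alpha\le C\alpha^{-3/10}X^2$. At all other points $|X|\le2|(1-\Pi)X|$, and we use $2|X|^3/\alpha\le X^4/(4\alpha^2)+4X^2$. Therefore
$$\frac2\alpha\int|X|^3\le\frac1{4\alpha^2}\int X^4+C\alpha^{-1/5}\|X\|_{H^1}^2 .$$
If $\|\Pi W\|_2>\alpha^{1/2}$, the same bound holds with the last term replaced by $C\alpha^2|\mathbb T|$. This case contributes $O(\alpha^{-\infty})$ to the expectation.

The remaining cubic and quartic terms pair ${:}W^j{:}$ with functions $u$ of the form $\alpha^{-2}\Phi X^i$ with $i\le2$, or $\alpha^{-2}X^i$ with $i\le3$. We have $|\Phi|+|\nabla\Phi|\le C\alpha$ and $\|X\|_2^2\le\min\{Y,\alpha|\mathbb T|^{1/2}Y^{1/2}\}$. Hölder's inequality then gives
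$$\|u\|_1\le\alpha^{-1/2+C\varepsilon}Y^{3/4},\qquad\|\nabla u\|_1\le\alpha^{-1+C\varepsilon}Y .$$
By (3.3), these terms and the linear term contribute at most $\alpha^{-2/5}\mathcal WY^{7/8}$ to $|F|$. Since $\alpha^{-1/5}/\theta\to0$, the right side of (3.4) is at least
$$\mathbb E\big[c(Y-1)-\alpha^{-2/5}\mathcal WY^{7/8}\big]-1\ge-C-C\alpha^{-3}\,\mathbb E\mathcal W^8\ge-C .\qquad∎$$

### 3.5 The weights of two box events

Let $\mathcal G_+$ be the box event that $\eta=\phi-\alpha$ satisfies
$$\Big|\int_{[0,2w]\times[0,\ell]}\Big(\frac2\alpha{:}\eta^3{:}+\frac{{:}\eta^4{:}}{2\alpha^2}\Big)\Big|\le1,\qquad\Big|\int_I\eta(x,t)\,dt\Big|\le\alpha^{1/10}|I|^{7/8},\tag{3.6}$$
the second condition being required for $x\in\{0,2w\}$ and all intervals $I\subset[0,\ell]$. Let $\mathcal G_-=-\mathcal G_+$ and $\mathcal B=(\mathcal G_+\cup\mathcal G_-)^c$.

**Proposition 3.6.** *We have $z(\mathcal M)\le\alpha^Ce^{-\ell M}$ and $z(\mathcal B)\le\frac12$.*

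*Proof.* **The event $\mathcal M$.** By Lemma 3.4 and $M_1<0$, it suffices to show that $Z_{\mathbb T}[\mathcal N]\le\alpha^Ce^{-4\ell M}$.

We first fix the positions of the two kinks. Let $e_{i,y}(x,t)=(2\ell)^{-1/2}e(x-y_i)$, which is proportional to $\partial_{y_i}\Phi_y$. Suppose that $\phi$ is near $\Phi_{y'}$ with $y'\in\mathcal Y$, and let $y^*$ minimize $\|\Pi(\phi-\Phi_y)\|_2$ over $y\in\mathcal Y'$. For $|y-y'|_\infty\ge1$ we have $\|\Pi(\Phi_y-\Phi_{y'})\|_2\ge c\alpha$. Thus $y^*$ is an interior point, and $\langle\Pi(\phi-\Phi_{y^*}),e_{i,y^*}\rangle=0$ for $i=1,2$.

Now round $y^*$ to a point $y\in\mathcal Y'\cap\alpha^{-2}\mathbb Z^2$. Then $\eta=\phi-\Phi_y$ satisfies
$$\|\Pi\eta\|_2\le2\alpha^{3/5},\qquad B_y(\eta):=\frac12\sum_{i=1}^2\langle\eta,\Pi e_{i,y}\rangle^2\le1 .$$
Hence $\mathcal N$ is covered by at most $\alpha^5$ events of this form and their negatives. Let $\gamma=(1-\theta)^{-1}$. By (3.2), Hölder's inequality and Lemma 3.5, each of these events has weight at most
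$$Ce^{-4\ell M_{\rm cl}}\Big(\int e^{-\gamma(Q_{\Phi_y}+B_y)}d\mu\Big)^{1/\gamma}.$$

The Gaussian integral factorizes over the time frequencies $\nu\in\frac\pi\ell\mathbb Z$. The Wick constants of $\mathbb T$ and of the plane differ by $O(\alpha^{-\infty})$, which is negligible. A frequency $\nu\ne0$ contributes $\det_2(1+\gamma V\widetilde G_\nu)^{-1/2}$.

The term $B_y$ affects only $\nu=0$. By the last statement of Lemma 3.3 and $\|(1-\Pi)e_{i,y}\|_2\le C\alpha^{-1/10}$, the quadratic form for $\nu=0$ is at least $c(-\partial_x^2+4)$. Relative to $-\partial_x^2+4$ it is the identity plus an operator of bounded Hilbert–Schmidt norm. So this frequency contributes at most a constant.

By Lemma 3.3 and the monotonicity of $f$, the Gaussian integral is therefore at most
$$C\exp\Big(-\sum_{\nu\ne0}f(\nu)+C\theta\ell^3\Big)\le C\exp\Big(-\frac\ell\pi\int_{\mathbb R}f\Big)=Ce^{-4\ell M_1}.$$
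Since $M_1<0$ and $\gamma\ge1$, the first claim follows.

**The event $\mathcal B$.** We have $z(\mathcal B)^4\le Z_{\mathbb T}[\mathcal B]$. For $\Phi=\alpha$, both $S(\Phi)$ and $Q_\Phi$ vanish. Lemma 3.4, the symmetry $\phi\mapsto-\phi$, the Cauchy–Schwarz inequality and Lemma 3.5 give
$$Z_{\mathbb T}[\mathcal B]\le e^{-\alpha}+C\mu\big(\eta\text{ violates (3.6)}\big)^{1/2}.$$
Under $\mu$, the first integral in (3.6) has second moment at most $C|\mathbb T|\alpha^{-2}$. The second has variance at most $C|I|^2\log(2+|I|^{-1})$. By Kolmogorov's criterion, $\sup_I|I|^{-7/8}|\int_I\eta|$ has expectation at most $C\ell$. The probability therefore tends to zero as $\alpha\to\infty$. ∎

### 3.6 The lower bound

Consider the antiperiodic theory, and attach the sign of $m_i(\phi,j\ell)$ to the site $(i,j)$, for $0\le j\le n$. The signs are reversed under $i\mapsto i+L/w$. Whether two neighboring sites disagree is therefore well defined on the cylinder $i\in\mathbb Z/(L/w)\mathbb Z$. A plaquette is *mixed* if its four corners do not all have the same sign. This is a translate of the event $\mathcal M$.

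Form a graph whose vertices are the plaquettes, together with one vertex below the cylinder and one above it. Draw an edge across every bond whose endpoints disagree. Each plaquette has even degree, whereas the two extra vertices have odd degree by antiperiodicity. They must lie in the same component. Hence there is a self-avoiding nearest-neighbor path $\Gamma$ of mixed plaquettes from row $0$ to row $n-1$.

Fix such a path, and let $n_j\ge1$ be the number of its plaquettes in row $j$. The box of a plaquette overlaps only those of its two horizontal neighbors. We can thus select $r_j\ge\max\{1,n_j/3\}$ plaquettes of $\Gamma$ in row $j$ whose boxes have disjoint interiors.

Let $A_j$ be the self-adjoint operator, acting in the time direction, for the event that these plaquettes are mixed. Since $n$ is even, Hölder's inequality for traces and Lemma 3.1(ii) give
$$Z^-_{L,T}[\Gamma\text{ is mixed}]\le\operatorname{Tr}A_0\cdots A_{n-1}\le\prod_j(\operatorname{Tr}A_j^n)^{1/n}\le z^{\sum_jr_j}Z^+_{L,T},$$
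where $z=z(\mathcal M)$. There are at most $4^pL/w$ paths with $p$ plaquettes, and for each of them $\sum_jr_j\ge\max\{n,p/3\}$. Since $z$ is small,
$$\frac{Z^-_{L,T}}{Z^+_{L,T}}\le\frac Lw\sum_{p\ge n}4^pz^{\max\{n,p/3\}}\le L\,(64z)^n .$$
Proposition 3.6 now yields
$$-\frac1T\log\frac{Z^-_{L,T}}{Z^+_{L,T}}\ge M-C\frac{\log\alpha}\ell-\frac{\log L}T .\tag{3.7}$$

### 3.7 The upper bound

**Selecting a vacuum.** By Lemma 3.1 and Proposition 3.6, the event $\mathcal B$ has probability at most $\frac12$ in the periodic theory. By symmetry, $\mathcal G_+$ has probability at least $\frac14$. Applying Lemma 3.1(i) once more, we obtain
$$Z^+_{L,T}[\mathcal G_+(0)]\ge4^{-n}Z^+_{L,T}.\tag{3.8}$$

**Cutting out the slab.** Let $b=(b_0,b_1)$ be the restrictions of the field to the lines $x=0$ and $x=2w$. Let $K$ and $K_{\rm out}$ be the kernels of $e^{-2wH_T^+}$ and $e^{-(L-2w)H_T^+}$ with respect to the free vacuum measure, and let $db$ denote the product of two copies of that measure. By (3.1),
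$$Z^\pm_{L,T}=\int K_{\rm out}(b_1,b_0)\,K(b_0,\pm b_1)\,db .\tag{3.9}$$

Put $\beta_i=b_i-\alpha$ and $\Omega=\sqrt{-\partial_t^2+4}$. We expand $K(b_0,b_1)$ around the constant $\alpha$, and $K(b_0,-b_1)$ around the kink $\Phi=-\alpha k(x-w)$. Both backgrounds are constant near $\partial\Sigma$.

Let $g_\pm$ solve $Dg_\pm=0$ in $\Sigma$ with boundary values $(\beta_0,\pm\beta_1)$. Let $\mathbb E$ denote expectation over the free Dirichlet field $\zeta$ on $\Sigma$, and take all integrals in $S,Q,R$ over $\Sigma$. The Cameron–Martin formula and Mehler's formula give
$$\begin{aligned}K(b_0,b_1)&=\varrho(b)\,e^{q(b)}\,\mathbb E\,e^{-R_\alpha(g_++\zeta)},\\K(b_0,-b_1)&=\varrho(b)\,e^{-q(b)}\,e^{-S(\Phi)}\,\mathbb E\,e^{-(Q_\Phi+R_\Phi)(g_-+\zeta)},\end{aligned}\tag{3.10}$$
where $q(b)=\langle\beta_0,\Omega\sinh(2w\Omega)^{-1}\beta_1\rangle$.

The factor $\varrho(b)>0$ is the same in both lines. It consists of a normalization constant, the diagonal terms of the Mehler kernel, and the Cameron–Martin densities for the shifts of the two boundary fields. All of these are unchanged when $b_1$ and its shift change sign together.

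Let $\mathcal A$ be the set of $b$ for which the second condition in (3.6) holds in all $n$ boxes. On $\mathcal A$, for every interval $I$,
$$\Big|\int_I\beta_i\Big|\le\alpha^{1/10}\big(2|I|^{7/8}+|I|\big).$$
The Poisson kernel of $D$ in the strip, at distance $d$ from a boundary line, is a mixture of centered Gaussians in $t$. It is therefore even and decreasing in $|t|$. Its integral is at most $e^{-2d}$, and its maximum is at most $1/(\pi d)$. The layer cake representation and Hölder's inequality give
$$|g_\pm(x,t)|\le C\alpha^{1/10}d(x)^{-1/8}e^{-d(x)},\qquad d(x)=\min\{x,2w-x\}.\tag{3.11}$$
The same argument gives $\|e^{-\Omega}\beta_i\|_\infty\le C\alpha^{1/10}$. Hence $|q(b)|\le T\,O(\alpha^{-\infty})$ on $\mathcal A$.

On $\mathcal G_+(0)$ we have $b\in\mathcal A$ and $R_\alpha\ge-n$. By (3.8) and (3.10),
$$\int_{\mathcal A}K_{\rm out}\,\varrho\;db\ge e^{-Cn}Z^+_{L,T}.\tag{3.12}$$

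**Inserting the trial measure.** We claim that for $b\in\mathcal A$,
$$\log\mathbb E\,e^{-(Q_\Phi+R_\Phi)(g_-+\zeta)}\ge-T\Big(M_1+C\frac{\log\alpha}\ell\Big).\tag{3.13}$$
Let $Q^\delta(\zeta)=Q_\Phi(\zeta)+\frac{\delta^2}2\int\langle e,\zeta(\cdot,t)\rangle^2dt$. Tilting the law of $\zeta$ by $e^{-Q^\delta}$ produces the trial measure (2.2), whose expectation we denote by $\mathbb E_\delta$. It is well defined, because Lemma 1.1(i) and $v\ge v_0$ imply $h\ge0$ and $h+\delta^2|e\rangle\langle e|\ge\delta^2/2$.

By Jensen's inequality, the left side of (3.13) is at least
$$\log\mathbb E\,e^{-Q^\delta}-\mathbb E_\delta\big[Q_\Phi(g_-+\zeta)-Q^\delta(\zeta)\big]-\mathbb E_\delta R_\Phi(g_-+\zeta).\tag{3.14}$$
The middle expectation is at most $\frac12\int vg_-^2\le0$. We estimate the other two terms in turn.

*The Gaussian term.* On the support of $v$, the Dirichlet Wick constant differs from that of the plane by $O(\alpha^{-\infty})$. Up to an error $T\,O(\alpha^{-\infty})$, we thus have
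$$-2\log\mathbb E\,e^{-Q^\delta}=\sum_{\nu\in2\pi\mathbb Z/T}\Big[\log\det\big(1+(v+\delta^2|e\rangle\langle e|)\widetilde G_\nu\big)-\operatorname{Tr}v\widetilde G_\nu\Big].$$
For $|\nu|<\delta$ the bracket is at most $\delta^2$, since $\log\det(1+A)\le\operatorname{Tr}A$. For $|\nu|\ge\delta$ it equals
$$\log{\det}_2(1+v\widetilde G_\nu)+\log\big(1+\delta^2\langle e,(\nu^2+h)^{-1}e\rangle\big)\le f(\nu)+C\theta\ell^2\kappa^{-3}+\frac{\delta^2}{\nu^2},$$
by Lemma 3.3. The last term is the cost of the translation mode, and its sum is only $O(T\delta)$. This is the gain from the superposition (2.1).

By Lemma 1.1 and $T\ge2\ell$,
$$\sum_{|\nu|\ge\delta}f(\nu)\le\frac T{2\pi}\int_{|\nu|\ge\delta+2\pi/T}f\le2TM_1+CT\delta\log\ell .$$
Consequently $\log\mathbb E\,e^{-Q^\delta}\ge-T(M_1+C\delta\log\ell)$.

*The anharmonic term.* Let $\tau(x)=\mathbb E_\delta{:}\zeta(x,t)^2{:}$. For the free Dirichlet field, this quantity is $O(1+|\log d(x)|)$. To pass to the trial measure, apply the resolvent identity twice. The perturbation $v+\delta^2|e\rangle\langle e|$ is bounded, the operator (2.2) has norm at most $2\ell^2$, and the Dirichlet Green function is square integrable, uniformly in its pole. This gives $|\tau(x)|\le C(\ell^2+|\log d(x)|)$. With $g=g_-$,
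$$\mathbb E_\delta R_\Phi(g+\zeta)=\int_\Sigma\Big((U'(\Phi)-\Delta\Phi)g+\frac{2\Phi}{\alpha^2}(g^3+3g\tau)+\frac{g^4+6g^2\tau+3\tau^2}{2\alpha^2}\Big).$$
By (3.11) this is at most $T\alpha^{-1/2}$. Inserting both estimates into (3.14) proves (3.13).

### 3.8 Concluding the proof of Proposition 2.2

Restrict the integral (3.9) for $Z^-_{L,T}$ to $\mathcal A$. Then use (3.10), (3.13), (3.12) and $S(\Phi)=T(M_{\rm cl}+O(\alpha^{-\infty}))$. Since $n=T/\ell$, we obtain
$$Z^-_{L,T}\ge\exp\Big(-T\Big(M_{\rm cl}+M_1+C\frac{\log\alpha}\ell\Big)\Big)Z^+_{L,T}.$$
Together with (3.7), this proves Proposition 2.2, and hence Theorem 2.1. ∎

## 4 Remaining Proofs

*Proof of Lemma 1.1.* The function
$$u(x)=\frac{3\tanh^2x+3\kappa\tanh x+\kappa^2-1}{(\kappa+1)(\kappa+2)}\,e^{-\kappa x}$$
solves $(-\partial_x^2+v_0+\kappa^2)u=0$ and is asymptotic to $e^{-\kappa x}$ at $+\infty$. At $-\infty$, the product $e^{\kappa x}u(x)$ tends to
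$$\frac{(\kappa-1)(\kappa-2)}{(\kappa+1)(\kappa+2)}.$$
The zeros $\kappa=2$ and $\kappa=1$ give the eigenvalues $0$ and $3$ of $h_0$. The essential spectrum is $[4,\infty)$, so (i) follows.

By the Jost–Pais formula [17], the limit above equals $\det(1+v_0G_\nu)$. Since $\operatorname{Tr}v_0G_\nu=-6/\kappa$, we obtain the formula for $f$. Its asymptotics can be read off, and
$$\frac{df}{d\kappa}=\frac2{\kappa^2-1}+\frac4{\kappa^2-4}-\frac6{\kappa^2}>0 .$$

For (iii), let $F(b)=\int_0^\infty\big(\log\frac{\kappa-b}{\kappa+b}+\frac{2b}\kappa\big)d\nu$ with $b=2\sin\vartheta$. The substitution $\nu=2\sinh s$ gives
$$F'(b)=-2b^2\int_0^\infty\frac{d\nu}{\kappa(\kappa^2-b^2)}=-2\vartheta\tan\vartheta .$$
Hence $F(b)=-4(\sin\vartheta-\vartheta\cos\vartheta)$, and $M_1=(F(1)+F(2))/2\pi=\frac1{2\sqrt3}-\frac3\pi$. ∎

*Proof of Lemma 3.1.* (i) Let $A$ be the operator of $\mathcal E$ in the time direction. Hölder's inequality for traces gives
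$$\operatorname{Tr}Ae^{-(T-\ell)H_L^+}\le(\operatorname{Tr}A^n)^{1/n}(Z^+_{L,T})^{1-1/n},$$
and $\operatorname{Tr}A^n=Z^+_{L,T}[\mathcal E(0)]$.

(ii) We first note that $Z^+_{L,T}\ge1$. The coherent state with $\langle\phi\rangle=\alpha$ has energy $c^+(L)+3L\tau_L^2/(2\alpha^2)$, where $\tau_L=O(e^{-2L})$ is the difference of the Wick constants of the circle and the line. This is negative for large $L$, because $c^+(L)\le-cL^{-1/2}e^{-2L}$.

Now work in the space direction, and let $B$ be the operator of the slab event $\mathcal E(0)$. The quantity to be estimated is the trace of a product of the following factors:

- $r$ copies of $B$;
- semigroups $e^{-d_jH_T^+}$ with $\sum_jd_j=L-2wr$;
- in the antiperiodic case, the unitary $\mathsf s$.

Apply Hölder's inequality with exponent $p=L/2w\ge2$ for each $B$, and $L/d_j$ for the semigroups. The trace is then at most
$$\|B\|_p^r\,(Z^+_{L,T})^{1-r/p}\le\|B\|_2^r\,Z^+_{L,T}.$$
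Finally, $\|B\|_2^2$ is the partition function on the $4w\times T$ torus with $\mathcal E$ imposed in every box. In the time direction it equals $\operatorname{Tr}A'^n$ for a self-adjoint $A'$ with $\operatorname{Tr}A'^2=z(\mathcal E)^4$. Thus $\|B\|_2^2\le(\operatorname{Tr}A'^2)^{n/2}=z(\mathcal E)^{2n}$. ∎

*Proof of Lemma 3.2.* Item (i) follows from $\||\psi|-1\|_2^2\le2s(\psi)$ and the Poincaré inequality $\|\psi-\bar\psi\|_2^2\le Cw^2s(\psi)$, where $\bar\psi$ is the mean of $\psi$.

For (ii) we begin with a weighted version of Bogomolny's identity [4]. Let $u\ge0$ on $[0,d]$ with $u(0)=0$, and put
$$\rho=u'-(1-u^2),\qquad G(u)=u-\tfrac13u^3,\qquad\chi(x)=1-e^{-(d-x)/2}.$$
Then
$$\tfrac12u'^2+\tfrac12(1-u^2)^2=\tfrac12\rho^2+G(u)',\qquad G(u)\ge\tfrac23-\tfrac23(1-u^2)^2 .$$
Use the identity for the fraction $\chi$ of the energy density, and integrate by parts. Since $\chi(d)=0$ and $-\chi'=(1-\chi)/2$, we obtain
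$$\frac12\int_0^d\big(u'^2+(1-u^2)^2\big)\ge\frac23\chi(0)+\int_0^d\Big(\frac\chi2\rho^2+(1-\chi)\Big(\frac{u'^2}2+\frac{(1-u^2)^2}6\Big)\Big)\ge\frac23-e^{-d/2}+\frac{\|\rho\|_2^2}{12}.\tag{4.1}$$
The difference $r=u-\tanh$ solves $r'=\rho-(u+\tanh)r$ with $r(0)=0$. Hence $|r(x)|\le2\int_0^xe^{-(x-x')}|\rho(x')|\,dx'$, and
$$\|u-\tanh\|_2+\|u-\tanh\|_\infty\le C\|\rho\|_2 .\tag{4.2}$$

Next let $u$ be an $H^1$ function on the circle of length $4w$, with energy $E(u)=\frac12\int\big(u'^2+(1-u^2)^2\big)$. Assume that on each half of the circle, its two block averages are neither both larger than $\frac13$ nor both smaller than $-\frac13$. We claim that
$$\operatorname{dist}_{L^2}(u,\alpha^{-1}\mathcal K)^2\le Cw\,\xi,\qquad\xi:=E(u)-\tfrac83+e^{-\ell}.\tag{4.3}$$
If $\xi\ge c_0$ for a small fixed $c_0>0$, this follows from $\|u\|_2^2\le C(w+E(u))$. So let $\xi<c_0$.

The function $u$ has a zero $y_1\in[\frac w4,\frac{7w}4]$. Otherwise it would be, say, positive on this interval. Both block averages on $[0,2w]$ would then be at least $\frac12-(2E(u)/w)^{1/2}>\frac13$. In the same way we find a zero $y_2\in[\frac{9w}4,\frac{15w}4]$.

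Apply (4.1) and (4.2) to $|u|$ on the four arcs that join $y_1$ and $y_2$ to the points $0$ and $2w$. Each arc has length at least $w/4$. It follows that $\xi>0$, and that $|u|$ is within $C\sqrt\xi$ of $|\Phi_y|/\alpha$ in both $L^2$ and $L^\infty$.

In particular, all zeros of $u$ lie within $C\sqrt\xi$ of $y_1$ or $y_2$. So $u$ has a constant sign on each of the two remaining arcs. The assumption on the averages forces these signs to be opposite, and (4.3) follows.

We now turn to $\psi$. If $s(\psi)\ge\frac{16}3\ell+1$, then (ii) follows from $\|\psi\|_2^2\le C(|\mathbb T|+s(\psi))$. Otherwise
$$|m_i(\psi,t)-m_i(\psi,t')|^2\le\frac{2\ell}w\,s(\psi)\le\frac C\ell ,$$
so (4.3) applies to $\psi(\cdot,t)$ for almost every $t$. We have
$$\Xi:=s(\psi)-\tfrac{16}3\ell+2\ell e^{-\ell}=\int_0^{2\ell}\xi(t)\,dt+\tfrac12\|\partial_t\psi\|_2^2,$$
where both terms on the right are nonnegative. Choose $t_0$ with $\xi(t_0)\le\Xi/2\ell$. For all $t$ we have $\|\psi(\cdot,t)-\psi(\cdot,t_0)\|_2^2\le2\ell\,\Xi$. Hence $\operatorname{dist}_{L^2(\mathbb T)}(\psi,\alpha^{-1}\mathcal K)^2\le C(w+\ell^2)\Xi$. ∎

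*Proof of Lemma 3.3.* The wells of $V$ have disjoint supports. We can therefore regard $J=\gamma|V|^{1/2}\widetilde G_\nu|V|^{1/2}$ as an operator on $N$ copies of $L^2(\mathbb R)$. Let $J_0$ be the direct sum of $N$ copies of $|v_0|^{1/2}G_\nu|v_0|^{1/2}$.

The kernel of $G_\nu$ is $e^{-\kappa|x-x'|}/2\kappa$, so $\|J_0\|_{\rm HS}\le C\kappa^{-3/2}$. Since $h_0\ge0$ and $|v_0|\le6$,
$$-\partial_x^2+\kappa^2\ge(1+\nu^2/6)\,|v_0| .$$
Thus $J_0\le1-c\ell^{-2}$ for $|\nu|\ge\delta$.

By the method of images, the boundary conditions and the coupling between the two wells change the Green function on the support of $V$ by $O(e^{-\kappa w/4})$. Moreover,
$$\big||v|^{1/2}-|v_0|^{1/2}\big|\le Ce^{-|x|}1_{|x|\ge\ell}.$$
Together with $\gamma-1\le2\theta$, this gives $\|J-J_0\|_{\rm HS}\le C\theta\kappa^{-3/2}$.

As $\theta\ell^2\to0$, all the operators $J_s=J_0+s(J-J_0)$, $0\le s\le1$, are at most $1-c\ell^{-2}$. The case $s=1$ gives the claimed positivity. The determinant estimate follows by integrating
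$$\Big|\frac d{ds}\log{\det}_2(1-J_s)\Big|=\big|\operatorname{Tr}J_s(1-J_s)^{-1}(J-J_0)\big|\le C\ell^2\theta\kappa^{-3}.$$

For the last statement, choose a partition of unity $\chi_1^2+\chi_2^2=1$ on the circle, with $\chi_i=1$ on the support of the $i$-th well and $|\chi_i'|\le C/w$. We take each $\chi_i$ to be supported in an arc. The IMS localization formula reduces the claim to the line, where $h_0+|e_0\rangle\langle e_0|\ge1$ by Lemma 1.1(i). The errors are $O(w^{-2}+\theta)+O(\alpha^{-\infty})$. ∎
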